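\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{On Line Bundles with Vanishing Weight-One Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
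\maketitle

\begin{abstract}
If $B$ is a line bundle on a smooth projective curve $X$ then the Koszul group $K_{p,1}(X,B;L)$ vanishes for all sufficiently positive $L$ exactly when $B$ is $p$-very ample. This is the gonality theorem of Ein and Lazarsfeld, who asked what happens in higher dimension. We prove the same statement for every $p$ on every smooth projective surface, where it was known for $p\le3$. We also show that in dimension $d\ge3$ it holds precisely when $p\le1$, or when $p=2$ and $d\le4$. The proof for surfaces rests on the determinants used by Saunders to construct Lagrangians with reduced-order Euler--Lagrange equations.

\medskip\noindent
\emph{Key words:} Koszul cohomology; $p$-very ample; Hilbert scheme of points

\noindent
\emph{Mathematics Subject Classification:} 13D02; 14C05; 14C20
\end{abstract}

\section{Introduction}

If $B$ and $L$ are line bundles on a smooth complex projective variety $X$ of dimension $d\ge1$, then the weight-one Koszul group $K_{p,1}(X,B;L)$ is the middle cohomology of
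\begin{gather*}
\bw{p+1}H^0(L)\otimes H^0(B)\to\bw{p}H^0(L)\otimes H^0(B\otimes L)\to\bw{p-1}H^0(L)\otimes H^0\big(B\otimes L^2\big).
\end{gather*}
The bundle $B$ is called \emph{$p$-very ample} if $H^0(B)\to H^0(B|_Z)$ is surjective for every subscheme $Z\subset X$ of length $p+1$. This paper determines the values of $d$ and $p$ for which the equivalence
\begin{gather}\label{Eq}
K_{p,1}(X,B;L)=0\ \text{ for } L\gg0\qquad\Longleftrightarrow\qquad B\text{ is $p$-very ample}
\end{gather}
holds for all $X$ and $B$.

For curves, \eqref{Eq} is a theorem of Ein and Lazarsfeld~\cite{EL15}, proved using Voisin's approach to syzygies through Hilbert schemes~\cite{Voi02}. The case $B=K_X$ is the gonality conjecture of Green and Lazarsfeld: the gonality of a curve may be read from the resolution of any one embedding of large degree. The problem of extending the theorem to higher dimension is raised in \cite[Problem~4.12]{EL18} and in~\cite{ELY16}.

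Two partial answers are known. Ein, Lazarsfeld and Yang~\cite{ELY16} obtained the vanishing when $B$ is $p$-jet very ample; this agrees with $p$-very ampleness if $d=1$ or $p\le1$, but is otherwise a stronger hypothesis. The closest earlier work is that of Agostini~\cite{Ago22}, who proved the implication from left to right in \eqref{Eq} in every dimension, and the converse for surfaces when $p\le3$. To our knowledge the other cases have remained open.

We shall show that \eqref{Eq} holds for all $X$ and $B$ if, and only if,
\begin{gather}\label{Range}
d\le2,\qquad\text{or}\qquad p\le1,\qquad\text{or}\qquad p=2\ \text{ and }\ d\le4 .
\end{gather}
Thus the gonality theorem extends in full to surfaces, and to no higher dimension.

The idea for surfaces comes from the calculus of variations. Saunders~\cite{Sau18} showed that a determinant whose rows and columns are labelled by multi-indices, such as
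\begin{gather}\label{Det}
\Delta=\begin{vmatrix}
u_{I_1+J_1}&\cdots&u_{I_1+J_m}\\
\vdots&\ddots&\vdots\\
u_{I_m+J_1}&\cdots&u_{I_m+J_m}
\end{vmatrix},
\end{gather}
is a Lagrangian whose Euler--Lagrange equations lose their terms of highest order. The reason is that, for every multi-index $M$,
\begin{gather}\label{Red}
\sum_{J+K=M}\frac{\partial^2\Delta}{\partial u_J\,\partial u_K}=0 .
\end{gather}
We regard the variables $u_I$ as the moments $\sum_i c_iz_i^I$ of $n$ weighted points. Equation~\eqref{Red} then says that $\Delta$ is affine in each weight $c_i$, however large $n$ may be. This allows us to transfer functions from the Hilbert scheme of $m$ points to the Hilbert scheme of $n$ points. Together with a theorem of Haiman, the transfer gives a cohomology vanishing theorem whose range is independent of $n$. Agostini had reduced the surface case to a statement of this kind, and had verified it in low degree.

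Section~\ref{S2} fixes notation and records the results we quote. In Section~\ref{S3} we use the determinants \eqref{Det} to prove the vanishing theorem, and in Section~\ref{S4} we deduce \eqref{Eq} in the range~\eqref{Range}. Section~\ref{S5} constructs counterexamples in all the remaining cases, and Section~\ref{S6} confirms the smallest one on a threefold by a separate calculation.

\section{Notation and conventions}\label{S2}

We work over $\C$, and varieties are irreducible. A statement holds \emph{for $L\gg0$} if, given any line bundle $P$ and any ample line bundle $A$, it holds for $L=P\otimes A^k$ with all large $k$. When discussing $K_{p,1}$ we put $n=p+1$. We write $S$ for the coordinate ring of $\A^d$, with graded pieces $S_k$, homogeneous maximal ideal $\mf$ and monomials $z^I$. A wedge product $f_1\wedge\dots\wedge f_n$ of functions is identified with the alternating function $\det(f_i(z_k))$. For Cohen--Macaulay rings and canonical modules we refer to~\cite{BH93}.

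Let $X^{(n)}$ be the symmetric product, and let $L_{(n)}$ be the line bundle on it obtained by descent from $L^{\boxtimes n}$; it is ample when $L$ is. Two coherent sheaves on $X^{(n)}$ are obtained by direct image from $X^n$. The first, $\Ac$, consists of the alternating functions. The second, $\Zc$, consists of the sections of $\mathrm{pr}_1^*B$ which are alternating in $z_2,\dots,z_n$ and vanish on each diagonal $z_1=z_k$. The global sections of $\Ac\otimes L_{(n)}$ form $\bw{n}H^0(L)$, and those of $\Zc\otimes L_{(n)}$ are the Koszul cycles in $\bw{p}H^0(L)\otimes H^0(B\otimes L)$. The Koszul differential is induced by
\begin{gather}\label{Mult}
H^0(B)\otimes\Ac\to\Zc,\qquad v\otimes g\mapsto v(z_1)g .
\end{gather}
So, by Serre vanishing, if \eqref{Mult} is surjective then $K_{p,1}(X,B;L)=0$ for $L\gg0$; compare~\cite{ELY16}. If $U\subset X$ is an affine open set on which $B$ is trivial then the Koszul complex $\bw{\bullet}\Oc(U)\otimes\Oc(U)$ is exact, as wedge product with $1$ is a contracting homotopy. Hence, over $U^{(n)}$,
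\begin{gather}\label{Span}
\Zc\text{ is spanned by the products }f(z_1)g,\qquad f\in\Oc(U),\quad g\in\bw{n}\Oc(U).
\end{gather}

Now let $d=2$. The Hilbert scheme $X^{[n]}$ is a smooth variety of dimension $2n$~\cite{Fog68}. The morphism $\mu\colon X^{[n]}\to X^{(n)}$ is projective and birational, and its fibre over a cycle with $l$ distinct points has dimension $n-l$~\cite{Bri77}. The tautological bundle $B^{[n]}$ has fibre $H^0(B|_Z)$ at $Z$. We put $\delta=\det\Oc^{[n]}$, so that $\det B^{[n]}=\delta\otimes\mu^*B_{(n)}$.

For the affine plane we write $H_n$ for the Hilbert scheme, which has trivial canonical bundle, and $R_n$ for the ring of symmetric polynomials in $z_1,\dots,z_n\in\A^2$, with $R_0=\C$. This ring is Cohen--Macaulay and is generated by the power sums $\sum_iz_i^I$. The following result is the part of \cite[Theorem~2.1]{Hai02} invariant under the symmetric group.

\begin{Theorem}[Haiman]\label{Haiman}
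For every $l\ge0$ the bundle $\big(\Oc^{[n]}\big)^{\otimes l}$ on $H_n$ has no higher cohomology, and the natural map from $R_n\otimes S^{\otimes l}$ to its space of sections is surjective.
\end{Theorem}

By symmetrizing and alternating the factors we obtain the corresponding statements for $\delta^k\otimes\Sym^j\Oc^{[n]}$, where $j,k\ge0$. The alternating polynomials already form an $R_n$-module, so that for $k\ge1$ we have a surjection
\begin{gather}\label{Onto}
\big(\bw{n}S\big)^{\otimes k}\otimes\Sym^jS\to H^0\big(H_n,\delta^k\otimes\Sym^j\Oc^{[n]}\big).
\end{gather}

\section{The vanishing property}\label{S3}

Our aim in this section is to show that, for $j\ge1$, the dual of $\Sym^j\Oc^{[n]}$ has no cohomology on $H_n$ in degree $j$ or above.

Let $T_n$ be the total space of the dual of $\Oc^{[n]}$. A point of $T_n$ is a pair $(Z,w)$, where $w$ is a linear functional on $\Oc(Z)$, and the ring of functions on $T_n$ is
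\begin{gather*}
E_n=\bigoplus_{j\ge0}E_{n,j},\qquad E_{n,j}=H^0\big(H_n,\Sym^j\Oc^{[n]}\big).
\end{gather*}
If $Z=\{z_1,\dots,z_n\}$ is reduced then $w(f)=\sum_ic_if(z_i)$ for some weights $c_i$. By Theorem~\ref{Haiman} we may therefore identify $E_n$ with the $R_n$-subalgebra of $\C[z_1,\dots,z_n,c_1,\dots,c_n]$ generated by
\begin{gather}\label{Moments}
u_I=w\big(z^I\big)=\sum_{i=1}^nc_iz_i^I ,
\end{gather}
where $j$ is the degree in the weights.

The two lowest degrees show what to expect. For $j=1$ the coefficient of $c_1$ identifies $E_{n,1}$ with the Cohen--Macaulay module $S\otimes R_{n-1}$. For $j=2$ the coefficient of $c_1^2$ maps $E_{n,2}$ onto that same module, and the kernel consists of the functions affine in each weight. One such function is
\begin{gather*}
u_0u_{2I}-u_I^2=\sum_{i<k}c_ic_k\big(z_i^I-z_k^I\big)^2 .
\end{gather*}
Each term on the right involves only two points, and the expression on the left makes sense for every $n$. We shall see that, for this reason, the whole kernel is determined by $H_2$. In general we filter by the number of weights which occur, and the step with $m$ weights is determined by~$H_m$.

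We begin with the cancellation from \cite[Theorem~5.1]{Sau18}, in the form we need.

\begin{Lemma}\label{Laffine}
After the substitution \eqref{Moments}, every monomial in an $m\times m$ determinant \eqref{Det} contains $m$ distinct weights.
\end{Lemma}
\begin{proof}
The left-hand side of \eqref{Red} is a sum over ordered pairs of rows $r\ne s$ and permutations $\tau$ satisfying $I_r+J_{\tau(r)}+I_s+J_{\tau(s)}=M$. The summand is the sign of $\tau$ times the product of the entries chosen by $\tau$ in the other rows. Exchanging $\tau(r)$ and $\tau(s)$ changes only the sign, and so \eqref{Red} holds. Consequently
\begin{gather*}
\frac{\partial^2\Delta}{\partial c_i^2}=\sum_Mz_i^M\sum_{J+K=M}\frac{\partial^2\Delta}{\partial u_J\,\partial u_K}=0 .
\end{gather*}
As $\Delta$ is homogeneous of degree $m$ in the weights, the result follows.
\end{proof}

Let $D_m\subset E_m$ be the ideal of functions which vanish when any one of $c_1,\dots,c_m$ is zero, and let $D_{m,j}$ be its part of degree $j$. The next lemma is related to the determinantal description of secant varieties of surfaces by Agostini and Park~\cite{AP25}.

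\begin{Lemma}\label{Ltop}
For $j\ge m\ge1$ there is an isomorphism of $R_m$-modules
\begin{gather*}
D_{m,j}\cong H^0\big(H_m,\delta^2\otimes\Sym^{j-m}\Oc^{[m]}\big),
\end{gather*}
and $D_{m,j}=0$ for $j<m$. As a vector space, $D_m$ is spanned by the products of $m\times m$ determinants \eqref{Det} with monomials in the $u_I$.
\end{Lemma}
\begin{proof}
The determinant of the bilinear form $(f,g)\mapsto w(fg)$ on $\Oc(Z)$ is a section $\theta$ of the pullback of $\delta^{-2}$ to $T_m$, of degree $m$ in $w$. Over the open set of reduced subschemes its divisor is the reduced divisor $c_1\cdots c_m=0$.

A component of the divisor of $\theta$ lying over the complement of that open set would, by dimension, be the full inverse image of a divisor in $H_m$. But the subschemes supported at $m-2$ or fewer points form a locus of codimension at least two. Every other subscheme is Gorenstein, so that the bilinear form is nondegenerate for general $w$. There is therefore no such component.

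As $T_m$ is smooth, it follows that $D_m$ consists of the products of $\theta$ with sections of $\delta^2$ on $T_m$, and this gives the first assertion. The second follows from \eqref{Onto} with $k=2$, because the product of $\theta$ with $\big(z^{I_1}\wedge\dots\wedge z^{I_m}\big)\otimes\big(z^{J_1}\wedge\dots\wedge z^{J_m}\big)$ is the determinant \eqref{Det}.
\end{proof}

Now let $F^m\subset E_n$ be the graded ideal of those functions in which every monomial contains at least $m$ distinct weights. Thus $F^1$ is the part of positive degree, and $F^{n+1}=0$.

\begin{Proposition}\label{Pfilt}
For $1\le m\le n$ there is an isomorphism of graded $R_n$-modules
\begin{gather*}
F^m/F^{m+1}\cong D_m\otimes R_{n-m},
\end{gather*}
where $R_n$ acts on the right-hand side through its inclusion in $R_m\otimes R_{n-m}$.
\end{Proposition}
\begin{proof}
Let $\rho$ be the substitution $c_{m+1}=\dots=c_n=0$. It is $R_n$-linear and sends the moments of $n$ points to the moments of the first $m$ points, so it maps $E_n$ into $E_m\otimes R_{n-m}$. It therefore maps $F^m$ into $D_m\otimes R_{n-m}$, and by symmetry its kernel is $F^{m+1}$.

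Take a product of an $m\times m$ determinant \eqref{Det} with a monomial in the $u_I$. Evaluated on $n$ points it lies in $F^m$, by Lemma~\ref{Laffine}, and its image under $\rho$ is the same expression evaluated on $m$ points. So by Lemma~\ref{Ltop} the $R_n$-module $\rho(F^m)$ contains $D_m\otimes1$.

A power sum of the last $n-m$ points is the difference between a power sum of all the points and one of the first $m$ points. Hence the ring $R_m\otimes R_{n-m}$ is generated by $R_n$ and $R_m\otimes1$. Since $D_m$ is an $R_m$-module, we obtain $R_n\cdot(D_m\otimes1)=D_m\otimes R_{n-m}$, as required.
\end{proof}

\begin{Theorem}\label{Tvan}
For every $n\ge1$ and $j\ge0$,
\begin{gather*}
H^i\big(H_n,\big(\Sym^j\Oc^{[n]}\big)^*\big)=0\qquad\text{whenever}\quad i\ge\max(j,1).
\end{gather*}
\end{Theorem}
\begin{proof}
The case $j=0$ is contained in Theorem~\ref{Haiman}, so let $j\ge1$. Write $\omega_n$ for the canonical module of $R_n$. If $\Ec$ is a vector bundle on $H_n$ without higher cohomology then, as $H_n$ has trivial canonical bundle, Grothendieck duality for $\mu$ gives
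\begin{gather}\label{Dual}
H^i(H_n,\Ec^*)\cong\Ext^i_{R_n}\big(H^0(H_n,\Ec),\omega_n\big).
\end{gather}
We must therefore show that $\Ext^i_{R_n}(E_{n,j},\omega_n)=0$ for $i\ge j$.

By Proposition~\ref{Pfilt}, $E_{n,j}$ has a filtration with quotients $D_{m,j}\otimes R_{n-m}$ for $1\le m\le\min(j,n)$. The ring $R_m\otimes R_{n-m}$ is a finite Cohen--Macaulay extension of $R_n$, with canonical module $\omega_m\otimes\omega_{n-m}$. Duality for this extension, followed by Lemma~\ref{Ltop} and by \eqref{Dual} for $H_m$, gives
\begin{align*}
\Ext^i_{R_n}(D_{m,j}\otimes R_{n-m},\omega_n)&\cong\Ext^i_{R_m}(D_{m,j},\omega_m)\otimes\omega_{n-m}\\
&\cong H^i\big(H_m,\big(\delta^2\otimes\Sym^{j-m}\Oc^{[m]}\big)^*\big)\otimes\omega_{n-m}.
\end{align*}
The variety $H_m$ is projective over $\Spec R_m$ with fibres of dimension at most $m-1$. So the last group vanishes for $i\ge m$, and in particular for $i\ge j$.
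\end{proof}

\section{Weight-one syzygies}\label{S4}

The implication from left to right in \eqref{Eq} is proved in~\cite{Ago22}, and also follows from Lemma~\ref{Lobs} below, so in this section we need consider only the converse. The use of the Buchsbaum--Rim complex in the next proof is due to Agostini.

\begin{Theorem}\label{Tsurf}
Let $B$ be a line bundle on a smooth projective surface $X$, and let $p\ge0$. Then $K_{p,1}(X,B;L)=0$ for $L\gg0$ if, and only if, $B$ is $p$-very ample.
\end{Theorem}
\begin{proof}
Suppose $B$ is $p$-very ample. The evaluation map $H^0(B)\otimes\Oc\to B^{[n]}$ on $X^{[n]}$ is then surjective; let $\mathcal{M}$ be its kernel. The Buchsbaum--Rim complex, tensored with $\delta$, is a finite resolution $\dots\to\mathcal{C}_1\to\mathcal{C}_0\to\mathcal{M}\otimes\delta\to0$ with
\begin{gather*}
\mathcal{C}_j=\bw{n+1+j}H^0(B)\otimes\big(\Sym^jB^{[n]}\big)^*\otimes\mu^*B_{(n)}^{-1}.
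\end{gather*}

Any finite subset of $X$ has an analytic neighbourhood which is isomorphic to an open subset of $\C^2$ and on which $B$ is trivial. Direct images under $\mu$ may therefore be computed on $H_n$. So Theorem~\ref{Tvan} gives $R^{j+1}\mu_*\mathcal{C}_j=0$ for all $j\ge0$, and \eqref{Onto} gives $\mu_*\delta=\Ac$. It follows that $R^1\mu_*(\mathcal{M}\otimes\delta)=0$, and hence that
\begin{gather*}
H^0(B)\otimes\Ac\to\mu_*\big(B^{[n]}\otimes\delta\big)
\end{gather*}
is surjective.

With $f$ and $g$ as in \eqref{Span}, we may thus write $f\otimes g=\sum_av_a\otimes g_a$ as sections of $B^{[n]}\otimes\delta$ over $U^{[n]}$, where $v_a\in H^0(B)$ and the $g_a$ are alternating. Evaluation at reduced subschemes gives $f(z_1)g=\sum_av_a(z_1)g_a$. So \eqref{Mult} is surjective.
\end{proof}

\begin{Corollary}
Let $X$ be a smooth projective surface with $H^1(\Oc_X)=0$, and put $r=h^0(L)-1$. The weight-two Koszul group $K_{r-2-p,2}(X,\Oc_X;L)$ vanishes for $L\gg0$ if, and only if, $K_X$ is $p$-very ample.
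\end{Corollary}
\begin{proof}
For $L\gg0$ we have $H^1(L)=0$, so that this group is dual to $K_{p,1}(X,K_X;L)$ by Green's duality theorem \cite[Theorem~2.c.6]{Gre84}.
\end{proof}

The other cases of \eqref{Range} may be treated directly. Those with $d=1$ or $p\le1$ are in \cite{EL15,ELY16}.

\begin{Proposition}\label{Ptwo}
If $d\le4$ and $B$ is $2$-very ample then $K_{2,1}(X,B;L)=0$ for $L\gg0$.
\end{Proposition}
\begin{proof}
Let $\nf$ be the maximal ideal of a cycle $\sum n_ix_i$ in $X^{(3)}$, and let $Q$ be the fibre there of the cokernel of \eqref{Mult}. By \eqref{Span}, $Q$ is spanned by the classes $[f,g]$ of the products $f(z_1)g$. We must show that $Q=0$.

The function $f(z_1)$ is a root of $\prod_k(t-f(z_k))$, a polynomial in $t$ with symmetric coefficients. So the functions $\prod_i(f-f(x_i))^{n_i}$, acting through $z_1$, annihilate $\Zc/\nf\Zc$. As $f$ varies they generate the ideal $\prod_i\mf_{x_i}^{n_i}$, and hence $[f,g]$ depends only on the class of $f$ modulo that ideal. If every $n_i\le2$ then each linear functional on the quotient by the ideal factors through a subscheme of length at most three. In that case $H^0(B)$ maps onto the quotient, and $Q=0$.

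There remains a cycle $3x$. Trivialize $B$ near $x$ by a global section, and take further global sections as local coordinates. After completion we may then work at the origin of $\A^d$. The image of $H^0(B)$ in $S/\mf^3$ is $S_0\oplus S_1\oplus V_2$ for some $V_2\subset S_2$. By considering subschemes of length three on lines through the origin, we see that $V_2$ has no base point in $\PP^{d-1}$.

Put $z_k=z+\zeta^ka+\zeta^{-k}b$, where $\zeta$ is a primitive cube root of unity. The invariants of the cyclic permutations are generated by the coordinates of $z$, the products $a_ib_j$, the cubics in $a$ and the cubics in $b$; and a transposition exchanges $a$ and $b$. So the alternating polynomials are generated over the symmetric ones by
\begin{gather*}
\ell(a)\ell'(b)-\ell'(a)\ell(b)\qquad\text{and}\qquad\ell(a)^3-\ell(b)^3,\qquad\ell,\ell'\in S_1 .
\end{gather*}
These are nonzero multiples of $1\wedge\ell\wedge\ell'$ and $1\wedge\ell\wedge\ell^2$. In particular the cubic part of $\Ac/\nf\Ac$ is a quotient of the irreducible $\mathrm{GL}_d$-module $S_3$. By Schur's lemma the class of $1\wedge\ell\wedge q$, for $q\in S_2$, therefore depends only on the product $\ell q$.

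Now expand a $4\times4$ determinant in which the row for $z_1$ is repeated. With the functions $1,\ell,\ell',q$, and then with $1,\ell,q,q'$, we obtain
\begin{gather*}
[q,1\wedge\ell\wedge\ell']=0,\qquad[q,1\wedge\ell\wedge q']=[q',1\wedge\ell\wedge q].
\end{gather*}
Thus $Q$ is spanned by the values of $[\ell_1\ell_2,1\wedge\ell_3\wedge\ell_4\ell_5]$. This expression is symmetric in its first two arguments, symmetric in its last three, and invariant under $(14)(25)$, so it is totally symmetric. It follows that $Q$ is a quotient of $S_5/V_2S_3$. But $V_2$ contains a regular sequence of $d$ quadrics, and the ideal they generate contains $S_{d+1}$. As $d\le4$ we have $Q=0$.
\end{proof}

\section{Counterexamples}\label{S5}

We now show that \eqref{Eq} fails outside the range \eqref{Range}. For a finite scheme $\Gamma\subset\A^d$ and a functional $w\in\Oc(\Gamma)^*$, let $Z_w\subset\Gamma$ be the smallest subscheme through which $w$ factors. It is Gorenstein, and $\Oc(Z_w)^*=Sw$. We call its length the \emph{rank} of $w$. This is the rank of the matrix $\big(w\big(z^{I+J}\big)\big)$, so that the functionals of rank at most $n$ form a closed cone, defined by determinants~\eqref{Det}.

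The first two lemmas reduce the problem to one about subspaces of $\Oc(\Gamma)$.

\begin{Lemma}\label{Lreal}
Let $n=p+1\ge2$, and let $V\subset\Oc(\Gamma)$ be a subspace annihilated by no nonzero functional of rank at most $n$. Then there are a smooth projective variety $X\supset\Gamma$ of dimension $d$ and a $p$-very ample line bundle $B$ on $X$, trivialized on $\Gamma$, such that $V$ is the image of $H^0(B)$.
\end{Lemma}
\begin{proof}
Enlarge $\Gamma$, replacing $V$ by its inverse image, so that at each of its points $\Gamma$ is defined in $\A^d$ by the $e$-th power of the maximal ideal, where $e\ge n$. By hypothesis $V$ maps onto $\Oc(Z)$ for every $Z\subset\Gamma$ of length at most $n$. In particular it embeds $\Gamma$ in a projective space $\PP^s$, which we regard as a linear subspace of $\PP^N$.

Let $X$ be the intersection of $N-d$ general hypersurfaces of large degree containing $\Gamma$, and let $B=\Oc_X(1)$. Then $X$ is smooth away from $\Gamma$ by Bertini's theorem, and along $\Gamma$ because $\Gamma$ has embedding dimension $d$. As a complete intersection, $X$ is connected and every section of $B$ comes from a linear form. So $H^0(B)$ has image $V$. By comparing lengths, $\Gamma$ is also defined in $X$ by $e$-th powers of maximal ideals.

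Suppose $Z\subset X$ has length $n$ and fails to impose independent conditions on linear forms. The part of $Z$ supported on $\Gamma$ is contained in $\Gamma$, and so imposes independent conditions. The remaining part $Z'$ therefore has length $m\ge1$, and fails to impose independent conditions on the linear forms vanishing on $\PP^s$. Thus $Z'$ lies in some $\PP^{s+m-1}$ containing $\PP^s$. The schemes $Z'$ of this kind form a family of dimension at most $(m-1)N+C$, with $C$ independent of $N$, whereas each of them imposes $m(N-d)$ independent conditions on the hypersurfaces. If $N>C+nd$ then a general $X$ contains none of them.
\end{proof}

\begin{Lemma}\label{Lobs}
Let $\Gamma\subset X$ be finite, trivialize $B$ on $\Gamma$, and let $V\subset\Oc(\Gamma)$ be the image of $H^0(B)$. For $L\gg0$, the vanishing of $K_{p,1}(X,B;L)$ has the following consequence. Given $f\in\Oc(\Gamma)$ and $g\in\bw{n}\Oc(\Gamma)$, there are $v_a\in V$ and $g_a\in\bw{n}\Oc(\Gamma)$ such that
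\begin{gather}\label{Obs}
w(f)\,g|_Z=\sum_aw(v_a)\,g_a|_Z\qquad\text{in }\det\Oc(Z)
\end{gather}
for every $Z\subset\Gamma$ of length $n$ and every $w\in\Oc(Z)^*$.
\end{Lemma}
\begin{proof}
Write $L=L_1\otimes L_2$, where restriction of sections to $\Gamma$ is surjective for each of $L_1$, $L_2$ and $B\otimes L_2$, and trivialize $L_1$ and $L_2$ on $\Gamma$. We may take $g=h_0\wedge\dots\wedge h_p$. Lift the $h_i$ to sections of $L_1$, lift $f$ to a section of $B\otimes L_2$, and lift $1$ to a section $s$ of $L_2$. As in the Green--Lazarsfeld construction \cite[Appendix]{Gre84},
\begin{gather*}
\sum_i(-1)^i\,sh_0\wedge\dots\wedge\widehat{sh_i}\wedge\dots\wedge sh_p\otimes fh_i
\end{gather*}
is a Koszul cycle. By hypothesis it is the boundary of some $\sum_ag_a\otimes v_a$. On restricting to $Z$, we find that $g\otimes f$ and $\sum_ag_a\otimes v_a$ have the same image under the Koszul differential
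\begin{gather*}
\bw{n}\Oc(Z)\otimes\Oc(Z)\to\bw{n-1}\Oc(Z)\otimes\Oc(Z).
\end{gather*}
This map is injective, as one sees by taking a basis of $\Oc(Z)$ containing $1$. Now apply $w$.
\end{proof}

As a first example take $p=2$, $d\ge5$ and $\Gamma=\Spec S/\mf^3$, and let $V$ be spanned by $S_0$, $S_1$ and the squares of the coordinates. A nonzero functional annihilating $V$ is given by a symmetric matrix with zero diagonal. That matrix has rank at least two, so the functional has rank at least four, and Lemma~\ref{Lreal} applies. For $a\in\C^d\setminus\{0\}$ let $Z$ be the subscheme $t^3=0$ of the line $t\mapsto ta$, and let $w(f)$ be the coefficient of $t^2$ in $f(ta)$. In the basis $1\wedge t\wedge t^2$, the elements $g|_Z$ are exactly the cubic forms in $a$. So \eqref{Obs} would give
\begin{gather}\label{Five}
a_1a_2a_3a_4a_5\in\big(a_1^2,\dots,a_d^2\big),
\end{gather}
which is false.

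For threefolds we contradict \eqref{Obs} by taking traces of differential forms. A \emph{test family} on $\Gamma$, of rank $n$ and index $r$, will mean a Gorenstein variety $Y$ with a $\C^*$-action, together with a morphism $w\colon Y\to\Oc(\Gamma)^*$ equivariant for scalar multiplication, such that:
\begin{enumerate}\itemsep=0pt
\item[(i)] $Y$ maps birationally to the closure $\overline Y$ of its image, and properly over the complement of a closed subset of $\overline Y$ of codimension at least two;
\item[(ii)] the general $w$ has rank $n$, so that $\delta=\det\Oc(Z_w)$ is a line bundle on a dense open set;
\item[(iii)] there is a nonzero rational section $\sigma$ of $\delta^{-1}\otimes\omega_Y$, homogeneous of degree $\dim Y-r$, such that $\sigma g$ is a regular section of $\omega_Y$ for every $g\in\bw{n}\Oc(\Gamma)$.
\end{enumerate}
Here the functions $w(f)$ and their differentials have degree one, and the sections $g$ of $\delta$ have degree zero. A product of test families on disjoint schemes is a test family on their union, and rank, dimension and index are all additive.

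\begin{Lemma}\label{Ltrace}
Suppose $\Gamma\subset\A^d$ carries a test family $Y$ of rank $n=p+1\ge2$ and positive index, and that the cone of all functionals on $\Oc(\Gamma)$ of rank at most $n$ has dimension $\dim Y$. Then there is a $p$-very ample line bundle $B$ on a smooth projective $d$-fold $X$ with $K_{p,1}(X,B;L)\ne0$ for $L\gg0$.
\end{Lemma}
\begin{proof}
Take a general subspace $V\subset\Oc(\Gamma)$ of dimension $\dim Y$. Its annihilator meets the cone only at the origin, so that $\overline Y\to V^*$ is finite, and Lemma~\ref{Lreal} provides $X$ and $B$.

By (i), the morphism $\pi\colon Y\to V^*$ is finite over the complement of a subset of codimension at least two. So the trace of a regular section of $\omega_Y$ is a regular top form on $V^*$. Every nonzero homogeneous top form on $V^*$ has degree at least $\dim V$. As the index is positive, $\Tr(\sigma g)=0$ for every $g$.

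Suppose \eqref{Obs} holds. By induction on degree, for any polynomial $\Phi$ on $\Oc(\Gamma)^*$ we may write $\Phi(w)g=\sum_a(\pi^*\Phi_a)g_a$, with polynomials $\Phi_a$ on $V^*$. Hence $\Tr(\Phi(w)\sigma g)=0$. The functions $\Phi(w)$ separate the points of a general fibre of $\pi$, so that $\sigma g=0$ for every $g$. This is impossible, because $\sigma\ne0$ and the sections $g$ generate $\delta$. The result now follows from Lemma~\ref{Lobs}.
\end{proof}

We now work in $\A^3$, and put $\Gamma_n=\Spec S/\mf^n$. We need two known facts. The Gorenstein subschemes of length $n$ form a smooth variety of dimension $3n$~\cite{CN09}. For $n\le11$ the subschemes of length $n$ supported at the origin form an irreducible family~\cite{JK21}; the curvilinear ones are therefore dense in it, and its dimension is $2n-2$. So for $1\le n\le11$ the functionals of rank $n$ supported at the origin form an irreducible variety of dimension $3n-2$.

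\begin{Lemma}\label{Lpunct}
For $3\le n\le10$ there is a test family on $\Gamma_n$ of rank $n$, dimension $3n-2$ and index $n-3$.
\end{Lemma}
\begin{proof}
Let $T$ be the smooth $4n$-dimensional variety of pairs $(Z,w)$, where $Z\subset\A^3$ has length $n$ and $w$ generates the $\Oc(Z)$-module $\Oc(Z)^*$. Over the reduced subschemes it has the nowhere vanishing top form $\bigwedge_i\big({\rm d}c_i\wedge{\rm d}^3z_i\big)$, of degree $n$.

The subschemes with $l$ points of support form a family of dimension $2n+l$, so there is only one boundary divisor, where two points collide. Near its general point write $z_{1,2}=z\pm\epsilon(1,\xi,\eta)$. Local coordinates for this pair are $z$, $\xi$, $\eta$, $\epsilon^2$, $c_1+c_2$ and $\epsilon(c_1-c_2)$. In these coordinates the positions contribute a factor $\epsilon^2{\rm d}\epsilon$ to the form, and the weights contribute $\epsilon^{-1}$; the product is $\frac12{\rm d}\big(\epsilon^2\big)$. So the form generates $\omega_T$ everywhere.

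The universal family $\Xi\to T$ is finite and flat, and its relative dualizing sheaf is generated by $w$. Thus $\Xi$ is Gorenstein, and $\omega_\Xi$ has a generator of degree $n+1$. Following Haiman's construction for the plane~\cite{Hai98}, let $Y\subset\Xi$ be the scheme of triples $(Z,w,x)$, with $x\in Z$, satisfying
\begin{gather*}
x=0,\qquad\tr_Z(f)=nf(x)\quad\text{for all }f\in\Oc(Z).
\end{gather*}
These equations form a section, of degree zero, of the bundle $\Oc^3\oplus\big(\Oc^{[n]}/\Oc\big)^*$ of rank $n+2$. They hold exactly when $Z$ is supported at the origin. So $Y$ is irreducible of the expected dimension $3n-2$, and hence is Gorenstein with $\omega_Y=\omega_\Xi|_Y\otimes\delta^{-1}$.

Near a curvilinear point we may write the ideal of $Z$ as $(h(x_1),x_2-\phi(x_1),x_3-\psi(x_1))$, with $h$ monic of degree $n$ and $\phi,\psi$ of smaller degree. By Newton's identities the equations of $Y$ become $h=x_1^n$ and $\phi(0)=\psi(0)=0$. So $Y$ is generically reduced and, being Cohen--Macaulay, is reduced.

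The space of all pairs $(Z,w)$, with $Z\subset\Gamma_n$ of length $n$ and $w\in\Oc(Z)^*$, is proper over $\Oc(\Gamma_n)^*$. Its part over the functionals of rank exactly $n$, with the reduced structure, is $Y$. The map onto those functionals is bijective, and the functionals of smaller rank have dimension $3n-5$. This gives (i) and (ii).

Finally the determinant $\theta$, defined as in Lemma~\ref{Ltop}, generates $\delta^{-2}$ on $T$ and has degree $n$. Its product with the generator of $\omega_\Xi$ is a generator $\sigma$ of $\delta^{-1}\otimes\omega_Y$, of degree $2n+1=\dim Y-(n-3)$.
\end{proof}

For larger ranks we use several copies of $\Gamma_4$.

\begin{Lemma}\label{Lfour}
The functionals of rank $k$ on $\Oc(\Gamma_4)$ form a set of dimension at most $5k/2$. There are test families on $\Gamma_4$ whose rank, dimension and index are
\begin{gather*}
(3,7,0),\qquad(4,10,1),\qquad(5,12,0),\qquad(6,15,-1).
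\end{gather*}
\end{Lemma}
\begin{proof}
Identify $\Oc(\Gamma_4)^*$ with the polynomials of degree at most three in $\Sym W$, where $W=S_1^*$ and $S$ acts by differentiation. For $1\le k\le4$ we have $3k-2\le5k/2$. For $k=5,6$ a curvilinear scheme of length $k$ does not lie in $\Gamma_4$, so by irreducibility the dimension is at most $3k-3\le5k/2$. If the cubic part of $w$ involves all three variables essentially then $w$ has rank eight. The other cubics form a set of dimension six, so for $k=7$ the dimension is at most $16$. For $k\ge8$ it is at most $\dim\Oc(\Gamma_4)=20$.

The first two families come from Lemma~\ref{Lpunct}. Each of the others will be the total space of a subbundle $\Ec$ of the trivial bundle with fibre $\Oc(\Gamma_4)^*$ over a smooth projective variety $G$. In both cases the general $w$ determines the point of $G$, so that (i) holds. The bundle $\omega_Y$ is the pullback of $\omega_G\otimes\det\Ec^*$, and sections pulled back from $G$ have degree equal to the rank of $\Ec$.

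For rank five let $G$ be the variety of flags $\ell\subset\Pi\subset W$, and let
\begin{gather*}
\Ec=\ell^3\oplus\big(\ell W+\Pi^2\big)\oplus W\oplus\C ,
\end{gather*}
a bundle of rank nine. Choose a basis $e_1,e_2,e_3$ adapted to the flag, with dual derivations $\partial_i$. For general $w$ the space $Sw$ has the basis $w,\partial_1w,e_1,e_2,1$. Put $\alpha=\ell^*$ and $\beta=(\Pi/\ell)^*$. As $\partial_2w$ and $\partial_3w$ lie in $\Pi\oplus\C$, the product
\begin{gather*}
P=w\wedge\partial_1w\wedge e_1\wedge e_2\wedge1
\end{gather*}
depends on the adapted basis only through the class of $e_2$ in $\Pi/\ell$. So $P$ is a rational section of $\delta^{-1}\otimes\beta$, of degree two, whose pairing with each $g$ is regular. The coefficient $\lambda$ of $e_2^2$ in $w$ is a section of $\beta^{-2}$ of degree one. We have
\begin{gather*}
\omega_G\otimes\det\Ec^*=\alpha^{-4}\beta^{-2}\otimes\alpha^6\beta^2=\alpha^2 ,
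\end{gather*}
and the bundle $\alpha^2\beta=\ell^*\otimes\det\Pi^*$ has a nonzero section $s$. So $\sigma=s\lambda P$ satisfies (iii), with degree $9+1+2=12$.

For rank six let $G\cong\PP^2$ be the variety of planes $\Pi\subset W$, and let $\Ec=\Pi^3\oplus\Pi W\oplus W\oplus\C$, a bundle of rank thirteen. The product
\begin{gather*}
P=w\wedge\partial_1w\wedge\partial_2w\wedge e_1\wedge e_2\wedge1
\end{gather*}
is now independent of the adapted basis, and spans $\det Sw$ for general $w$. The line bundle $\omega_G\otimes\det\Ec^*=\Oc(-3+6+2)$ has a nonzero section $s$. So $\sigma=sP$ satisfies (iii), with degree $13+3=16$.
\end{proof}

\begin{Theorem}\label{Tcounter}
Suppose that $d\ge3$ and $p\ge3$, or that $d\ge5$ and $p=2$. Then there is a $p$-very ample line bundle $B$ on a smooth projective $d$-fold $X$ with $K_{p,1}(X,B;L)\ne0$ for $L\gg0$.
\end{Theorem}
\begin{proof}
The case $p=2$ is the example leading to \eqref{Five}. Otherwise $n=p+1\ge4$, and we regard $\A^3$ as a subspace of $\A^d$. If $n\le10$ then Lemmas~\ref{Ltrace} and~\ref{Lpunct} apply with $\Gamma=\Gamma_n$.

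If $n\ge11$ then write $n=4k+n_0$, with $k\ge2$ and $3\le n_0\le6$. Let $\Gamma$ be a union of $k+1$ disjoint translates of $\Gamma_4$. From Lemma~\ref{Lfour} take the product of $k$ families of rank four and one of rank $n_0$. This has rank $n$, dimension $\lfloor5n/2\rfloor$ and index at least $k-1>0$. The rank of a functional on $\Oc(\Gamma)$ is the sum of the ranks of its components, so by the same lemma the cone of functionals of rank at most $n$ has dimension at most $\lfloor5n/2\rfloor$. It contains $\overline Y$, so equality holds and Lemma~\ref{Ltrace} applies.
\end{proof}

\begin{Corollary}
The equivalence \eqref{Eq} holds for all line bundles on all smooth projective $d$-folds if, and only if, $d$ and $p$ satisfy \eqref{Range}.
\end{Corollary}
\begin{proof}
Combine Theorem~\ref{Tsurf}, Proposition~\ref{Ptwo} and Theorem~\ref{Tcounter} with the cases $d=1$ and $p\le1$ of \cite{EL15,ELY16}.
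\end{proof}

\section{Discussion}\label{S6}

The failure of \eqref{Eq} in every dimension $d\ge3$ already follows from the case $p=3$, and that case may be checked without any information about Hilbert schemes.

For $a,b\in\C^3$ with $a\ne0$, let $Z\subset\Gamma_4$ be the subscheme $t^4=0$ of the arc $at+bt^2$, and let $w(f)$ be the coefficient of $t^3$ in $f\big(at+bt^2\big)$. The functions $w(f)$ generate the ring $C'$ whose generators are the cubics in $a$ and the $a_ib_j+a_jb_i$. Choose a six-dimensional subspace $V'\subset S_2\oplus S_3$ giving a system of parameters for $C'$, and put $V=S_0\oplus S_1\oplus V'$. A functional of rank at most four which annihilates $S_0\oplus S_1$ is either one of our functionals $w$, or a quadric of rank at most two. In both cases it is a point of $\Spec C'$, so that Lemma~\ref{Lreal} applies to $V$.

Let $C$ be the normal semigroup ring generated by the cubics in $a$ and all the products $a_ib_j$, each given degree one. It is Cohen--Macaulay of dimension six, and is finite and birational over $C'$. Setting the cubics to zero, and then symmetrizing under $a\leftrightarrow b$, maps $C$ onto a Cohen--Macaulay $C'$-module of dimension five. The kernel $N$ is therefore Cohen--Macaulay of dimension six, and so is free over $\C[V']$. We have $N_0=0$, and counting monomials gives
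\begin{gather*}
\dim N_1=10+3,\qquad\dim N_2=28+45+15,\qquad\dim N_3=55+108+126+45 .
\end{gather*}
The number of free generators of degree three is thus
\begin{gather*}
334-6\cdot88+15\cdot13=1 .
\end{gather*}
In the basis $1\wedge t\wedge t^2\wedge t^3$ the elements $g|_Z$ lie in $N_2$, because their terms of bidegree $(2,2)$ in $(a,b)$ are antisymmetric. Their components along that generator are therefore zero. If \eqref{Obs} held then the same would be true of the whole $C'$-module they generate. This is impossible, as that module has full rank in $N$.

Our counterexamples are complete intersections with $B=\Oc_X(1)$, and we do not know whether there are any with $B=K_X$. For surfaces the positivity of $L$ enters through Serre vanishing, so the argument gives no explicit bound, and finding one remains an open problem.

\end{document}
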